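# Purity of obstructions and the Bogomolov–Tian–Todorov theorem for 1-Du Bois singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Gorenstein complex variety with 1-Du Bois singularities that is affine, Calabi–Yau or Fano. We prove that every obstruction to deforming $X$ is detected at the points of codimension three. The singularities need not be isolated or local complete intersections. In particular, $X$ is unobstructed if it is terminal or 1-rational. It follows that affine terminal Gorenstein toric varieties are unobstructed in every dimension, which was known up to dimension four. We also determine exactly which affine Gorenstein toric varieties, smooth in codimension two, are unobstructed.

## 1. Introduction

We work over $\mathbb C$. A variety is *unobstructed* if every flat deformation over an Artin local ring lifts across every small extension. A Gorenstein variety $X$ is *Calabi–Yau* if it is proper and $\omega_X\cong\mathcal O_X$. It is *Fano* if it is projective and $\omega_X^{-1}$ is ample.

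Write $\underline\Omega^p_X$ for the Du Bois complexes and $\Omega^p_{X,h}=\mathcal H^0(\underline\Omega^p_X)$. Following Shen–Venkatesh–Vo [SVV], $X$ is *pre-1-Du Bois* if $\mathcal H^{>0}(\underline\Omega^p_X)=0$ for $p=0,1$. We use these facts from [SVV]:

- *1-Du Bois* varieties are pre-1-Du Bois and smooth in codimension 2.
- *1-rational* varieties are pre-1-Du Bois and smooth in codimension 3.
- Toric varieties are pre-1-Du Bois.

The *strict* 1-Du Bois condition requires $\Omega^p_X\cong\underline\Omega^p_X$ for $p=0,1$. It is much more restrictive. It fails already for $\mathbb C^4/\pm1$, where $x\,dy-y\,dx$ is not a Kähler differential.

### The problem and previous results

The Bogomolov–Tian–Todorov theorem says that Calabi–Yau manifolds are unobstructed. It fails for canonical singularities [Gr1]. Friedman and Laza proved it for canonical 1-Du Bois local complete intersections (lci). They raised the problem of extending their results beyond the lci case, pointing to the definitions of [SVV] (see [FL1, Corollary 1.5 and §1]). The best results known to me are the following.

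- **Non-isolated singularities.** Ning [Ni] proved unobstructedness for canonical Calabi–Yau varieties with *strict* 1-Du Bois singularities. He also showed that deformation invariance and base change fail for 1-Du Bois singularities. Ran [Ra] treated orbifolds and certain hypersurface quotients that are smooth in codimension 2. Fano varieties with lci 1-Du Bois singularities are unobstructed by [FL2].
- **Isolated singularities.** Namikawa [Na], Gross [Gr2], Imagi [Im], Friedman [Fr] and Tenie [Te] proved unobstructedness, or that obstructions are local, for various classes of Calabi–Yau and Fano varieties. Several of these results also hold for analytic spaces, which we do not consider.
- **Toric singularities.** Altmann [Al] found the versal deformations of isolated Gorenstein toric singularities. Filip and Zalar [FZ] proved that affine terminal Gorenstein toric varieties of dimension at most four are unobstructed, although their obstruction spaces can be nonzero.

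### New results

**Throughout Sections 1–6, $X$ is a Gorenstein variety of dimension $n\ge3$ that is smooth in codimension 2.** In particular, $X$ is normal.

Let $X_A$ be a deformation of $X$ and $A'\to A$ a small extension. The *obstruction locus* is the closed set of points that have no neighbourhood on which $X_A$ lifts to $A'$.

**Theorem A (purity).** Suppose that for every closed point $x$ the map
$$H^{n-2}_x(\Omega^1_{X,h})\longrightarrow H^{n-2}_x(\underline\Omega^1_X)\tag{$*$}$$
is injective. This holds, for example, if $X$ is pre-1-Du Bois. Then every obstruction locus is empty or has pure codimension 3.

**Theorem B (obstructions are local).** Suppose that $X$ is Calabi–Yau or Fano, is Du Bois, and is pre-1-Du Bois outside a finite set. If a deformation of $X$ lifts locally across a small extension, then it lifts globally.

**Corollary C.** Suppose that $X$ is pre-1-Du Bois and is affine, Calabi–Yau or Fano. Then a deformation lifts across a small extension if and only if it lifts near every point of codimension 3. In particular, an affine, Calabi–Yau or Fano Gorenstein variety is unobstructed if either

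1. it has 1-rational singularities, or
2. it is terminal and pre-1-Du Bois.

Case (2) includes general anticanonical hypersurfaces in Gorenstein terminal toric Fano varieties of any dimension. The condition in codimension 3 cannot be omitted: the cone over the del Pezzo surface of degree six is 1-Du Bois and obstructed [Al].

For a lattice polytope $P$, let $X_P$ be the affine Gorenstein toric variety defined by the cone over $P\times\{1\}$. It is smooth in codimension 2 exactly when every edge of $P$ has lattice length one.

**Theorem D.** Suppose that $\dim P\geq 2$ and every edge of $P$ has lattice length one. Then $X_P$ is unobstructed if and only if every two-dimensional face of $P$ is a triangle or a parallelogram. Every affine terminal Gorenstein toric variety, of any dimension, is unobstructed.

**Corollary E.** Every terminal toric Fano variety, of any dimension and any Gorenstein index, has unobstructed $\mathbb Q$-Gorenstein deformations.

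### Method

Kawakami and Witaszek [KW] express higher singularities as the injectivity of maps on local cohomology of differential forms, and they compare these maps for a fibre and its total space. Condition $(*)$ is one degree of their criterion [KW, Proposition 3.4]. Here the total space is the non-reduced scheme $X_A$.

For an affine $X$ of codimension $c$ in a smooth variety $W$, we construct a map
$$\sigma\colon T^2_X\longrightarrow H^{c+1}_X(\omega_W).$$
Comparing $X$ with $X_A$ shows that $\sigma$ kills obstructions. So $\sigma$ is a local analogue of the semiregularity maps of Bloch and Buchweitz–Flenner [BF]. Condition $(*)$ and the Hodge filtration then force $\ker\sigma$ to have pure codimension 3. No base change theorem for differential forms is needed.

## 2. Obstruction classes

It suffices to consider small extensions $0\to J\to A'\to A\to0$ with $J\cong\mathbb C$. For general $J$, apply the results to the quotients of $A'$ by hyperplanes in $J$.

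Write $L$ for the cotangent complex, taken over $\mathbb C$ unless stated otherwise. By [Il, III.2.1], the obstruction to lifting $X_A$ to $A'$ is the composite
$$L_{X_A/A}\to (L_{A/A'}\otimes_A\mathcal O_{X_A})[1]\to J\otimes\mathcal O_X[2].$$
The first arrow is the connecting map of the transitivity triangle. Since $L_{X_A/A}\otimes^L\mathcal O_X=L_X$, the obstruction is a class $\mathrm{ob}\in T^2_X=\operatorname{Ext}^2(L_X,\mathcal O_X)$. By construction,
$$\text{the composite }\ L_{X_A/A'}\to L_X\xrightarrow{\ \mathrm{ob}\ }\mathcal O_X[2]\ \text{ is zero.}\tag{2.1}$$
The same holds with $L_{X_A}$ in place of $L_{X_A/A'}$, because $L_{X_A}\to L_X$ factors through $L_{X_A/A'}$.

The obstruction locus is the support of the image of $\mathrm{ob}$ in $H^0(X,\mathcal Ext^2(L_X,\mathcal O_X))$.

We repeatedly use the following fact. If a coherent sheaf $\mathcal Q$ on a Gorenstein variety is supported in codimension at least $r$, then $\mathcal Ext^i(\mathcal Q,\omega)=0$ for $i<r$. Applied to the cohomology sheaves of $\tau_{\le-1}L_X$, it shows that $T^2_X=\operatorname{Ext}^2(\Omega^1_X,\mathcal O_X)$, and likewise for the sheaves. Put
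$$\mathcal F=\mathcal Ext^2(\underline\Omega^1_X,\omega_X),\qquad \mathcal G=\mathcal Ext^2(\Omega^1_{X,h},\omega_X),\qquad \mathcal T=\mathcal Ext^2(\Omega^1_X,\omega_X).$$
There are natural maps $\mathcal F\xrightarrow{\alpha}\mathcal G\to\mathcal T$. By local duality, **$(*)$ is injective for all $x$ exactly when $\alpha$ is surjective.**

**Lemma 2.1.** The map $\mathcal G\to\mathcal T$ is injective, and every associated point of $\mathcal T/\mathcal G$ has codimension 3.

*Proof.* Let $C_0$ be the cone of $\Omega^1_X\to\Omega^1_{X,h}$, and let $\mathcal Q$ be the cokernel of this map. The cohomology of $C_0$ lies in degrees $-1$ and $0$ and is supported in codimension at least 3. Hence
$$\mathcal Ext^{\le2}(C_0,\omega_X)=0,\qquad \mathcal Ext^3(C_0,\omega_X)=\mathcal Ext^3(\mathcal Q,\omega_X).\tag{2.2}$$
This gives an exact sequence $0\to\mathcal G\to\mathcal T\to\mathcal Ext^3(\mathcal Q,\omega_X)$.

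Locally, choose a regular sequence $f=(f_1,f_2,f_3)$ that annihilates $\mathcal Q$. Then $\mathcal Ext^3(\mathcal Q,\omega_X)\cong\mathcal Hom(\mathcal Q,\omega_X/f\omega_X)$. The sheaf $\omega_X/f\omega_X$ is Cohen–Macaulay, so all its associated points have codimension 3. ∎

## 3. Obstructions vanish in local cohomology

In this section $X=\operatorname{Spec}R$, and we fix an isomorphism $\omega_R\cong R$. Then $\mathrm{ob}$ lies in $T=\Gamma(X,\mathcal T)$.

Embed the scheme $X_A$ in an affine space $W=\operatorname{Spec}S$ over $\mathbb C$, with codimension $c\ge1$. Let $I'\subset I\subset S$ be the ideals of $X_A$ and $X$. Both $S/I'$ and $S/I$ are Cohen–Macaulay of pure dimension $n$.

Let $\mathfrak a$ be $I$ or $I'$, and put $B=S/\mathfrak a$. The natural maps
$$L_B\to L_{B/S}\to\mathfrak a/\mathfrak a^2[1]\to S/\mathfrak a^2[1]\tag{3.1}$$
induce a map
$$\iota_{\mathfrak a}\colon\operatorname{Ext}^{c+1}_S(S/\mathfrak a^2,\omega_S)\to\operatorname{Ext}^{c+2}_S(L_B,\omega_S).$$

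**Lemma 3.1.** The map $\iota_{I'}$ is injective, and $\iota_I$ is bijective.

*Proof.* We have $\operatorname{Ext}^i_S(B,\omega_S)=0$ for $i\ne c$. The first arrow of (3.1) has fibre $\Omega^1_S\otimes B$, and the third has cone $B[1]$. So both induce isomorphisms on $\operatorname{Ext}^{c+2}_S(-,\omega_S)$.

The second arrow has fibre $N=\tau_{\le-2}L_{B/S}$. Its cohomology is supported in codimension at least $c$, so $\operatorname{Ext}^{c+1}_S(N,\omega_S)=0$. This proves injectivity.

For $\mathfrak a=I$, the cohomology of $N$ is supported on $\operatorname{Sing}X$. Hence $\operatorname{Ext}^{c+2}_S(N,\omega_S)=0$ as well, which proves surjectivity. ∎

Duality for $S\to R$ gives $T=\operatorname{Ext}^{c+2}_S(L_R,\omega_S)$. Define
$$\sigma\colon T\xrightarrow{\ \iota_I^{-1}\ }\operatorname{Ext}^{c+1}_S(S/I^2,\omega_S)\longrightarrow H^{c+1}_I(\omega_S).$$

**Proposition 3.2.** $\sigma(\mathrm{ob})=0$.

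*Proof.* Let $e=\iota_I^{-1}(\mathrm{ob})$, and let $e'$ be its image in $\operatorname{Ext}^{c+1}_S(S/I'^2,\omega_S)$. By naturality of (3.1), $\iota_{I'}(e')$ is the composite
$$L_{X_A}\to L_X\xrightarrow{\mathrm{ob}}\omega_R[2]\to\omega_S[c+2].$$
This is zero by (2.1), so $e'=0$ by Lemma 3.1. Since $I'$ and $I$ have the same radical, $\sigma(\mathrm{ob})$ is the image of $e'$ in $H^{c+1}_I(\omega_S)$. ∎

## 4. The Hodge filtration on local cohomology

Let $X\subset W$ be any closed embedding of codimension $c\ge1$ in a smooth variety, with ideal sheaf $\mathcal I$. The sheaves
$$M^j=\mathcal H^{c+j}_X(\omega_W),\qquad j\ge0,$$
underlie mixed Hodge modules. We write $F_kM^j=\omega_W\otimes F_k\mathcal H^{c+j}_X(\mathcal O_W)$, with the indexing of [MP]. Thus $F_kM^j=0$ for $k<0$.

The next lemma is due to Chen, Dirks and Olano [CDO]. We include a short proof.

**Lemma 4.1.** For $j\ge1$ and $k\ge0$, the inclusion $F_kM^j\subset M^j$ factors $\mathcal O_W$-linearly through the natural map $\mathcal Ext^{c+j}_W(\mathcal O_W/\mathcal I^{k+1},\omega_W)\to M^j$.

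*Proof.* Let $u\colon U=W\setminus X\to W$ be the inclusion and $d=\dim W$. Choose a log resolution $\mu\colon Y\to W$ of $(W,X)$ that is an isomorphism over $U$, and put $E=\mu^{-1}(X)_{\rm red}$. Consider the filtered de Rham complex of right $\mu^{-1}\mathcal D_W$-modules with terms
$$\mathcal A^{-i}=\Omega_Y^{d-i}(\log E)\otimes\mu^*\mathcal D_W,\qquad F_k\mathcal A^{-i}=\Omega_Y^{d-i}(\log E)\otimes\mu^*F_{k-i}\mathcal D_W.$$
We use the birational description of the Hodge filtration in [MP]. It says that $R\mu_*\mathcal A\cong Ru_*\omega_U$, and that the map
$$R^{c+j-1}\mu_*F_k\mathcal A\to R^{c+j-1}u_*\omega_U=M^j$$
is injective with image $F_kM^j$.

Let $\mathcal A_0\subset\mathcal A$ be the subcomplex of forms without poles. Then $R\mu_*\mathcal A_0$ is the $\mathcal D$-module direct image of $\omega_Y$. It has a trace map to $\omega_W$, which is the identity over $U$.

We have
$$F_k\mathcal D_W\cdot\mathcal I^{k+1}\subset\mathcal I\cdot F_k\mathcal D_W,\qquad \mathcal I\cdot\Omega^p_Y(\log E)\subset\Omega_Y^p.$$
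So right multiplication by $\mathcal I^{k+1}$ carries $F_k\mathcal A$ into $\mathcal A_0$. Composing with the trace gives $R\mu_*F_k\mathcal A\otimes^L\mathcal I^{k+1}\to\omega_W$. By adjunction we get the first arrow in
$$R\mu_*F_k\mathcal A\to R\mathcal Hom(\mathcal I^{k+1},\omega_W)\to Ru_*\omega_U.$$
The composite is the natural map, because a morphism to $Ru_*\omega_U$ is determined by its restriction to $U$.

Now take cohomology in degree $c+j-1\ge1$, and use
$$\mathcal Ext^{c+j-1}(\mathcal I^{k+1},\omega_W)=\mathcal Ext^{c+j}(\mathcal O_W/\mathcal I^{k+1},\omega_W).\qquad∎$$

Let $\mathcal M=\mathbb D(\mathbb Q^H_X[n])$. Its cohomology modules are the $M^j$, with a Tate twist. The functor $\operatorname{Gr}\operatorname{DR}$ commutes with duality and computes the Du Bois complexes from $\mathbb Q_X^H$ (Saito; see [KW, §2.5]). Therefore
$$\operatorname{Gr}_k\operatorname{DR}(\mathcal M)\cong R\mathcal Hom(\underline\Omega^k_X,\omega_X)[k].$$
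With this indexing,
$$\operatorname{Gr}_1\operatorname{DR}(\mathcal H^j\mathcal M)=\big[F_0M^j\otimes T_W\to F_1M^j/F_0M^j\big],\tag{4.1}$$
placed in degrees $-1$ and $0$. Put $K=R\mathcal Hom(\underline\Omega^1_X,\omega_X)$, so that $\mathcal F=\mathcal H^2K$.

**Proposition 4.2.**

1. $\mathcal F\cong F_1M^1$.
2. $\mathcal F$ is supported in codimension at least 4 in $X$.
3. If $X$ is projective and $\mathcal L$ is ample, then $H^2(X,K\otimes\mathcal L)\to H^0(X,\mathcal F\otimes\mathcal L)$ is injective.

*Proof.* Since $X$ is Cohen–Macaulay, Lemma 4.1 with $k=0$ gives $F_0M^j=0$ for $j\ge1$. For such $j$, the complex (4.1) is the sheaf $F_1M^j$ in degree 0. Consider the triangle
$$\operatorname{Gr}_1\operatorname{DR}(\mathcal H^0\mathcal M)\to K[1]\to\operatorname{Gr}_1\operatorname{DR}(\tau_{\ge1}\mathcal M)\xrightarrow{+1}.$$
The first term lies in degrees at most 0. The third lies in degrees at least 1, with $j$-th cohomology sheaf $F_1M^j$. This proves (1). It also shows that
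$$\tau_{\le1}K\cong\operatorname{Gr}_1\operatorname{DR}(\mathcal H^0\mathcal M)[-1].\tag{4.2}$$

For (2) we use the theorem of Dao and Takagi [DT]. If $S$ is a regular local ring essentially of finite type over a field and $\operatorname{depth}S/I\ge3$, then $H^i_I(S)=0$ for $i>\dim S-3$. At a point $z$ of codimension 3 in $X$ we have $\dim\mathcal O_{W,z}=c+3$, so $M^1_z=0$. At points of smaller codimension $X$ is smooth.

For (3), Saito's vanishing theorem [Sa, Proposition 2.33] gives $H^i(X,\operatorname{Gr}_k\operatorname{DR}(\mathcal N)\otimes\mathcal L)=0$ for $i>0$ and every mixed Hodge module $\mathcal N$ on $X$. By (4.2), $H^2(X,\tau_{\le1}K\otimes\mathcal L)=0$. So $H^2(X,K\otimes\mathcal L)$ injects into $H^2(X,\tau_{\ge2}K\otimes\mathcal L)=H^0(X,\mathcal F\otimes\mathcal L)$. ∎

## 5. Proof of Theorem A

We now have two maps out of $\mathcal F$: the map $\alpha$, and a map supplied by Lemma 4.1. The following lemma makes it unnecessary to compare them. The first half of its proof is Orzech's argument.

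**Lemma 5.1.** Let $G$ be a finitely generated module over a noetherian ring. Let $F\subset G$ be a submodule that admits a surjection $\alpha\colon F\to G$. Then $F$ meets every nonzero submodule of $G$ nontrivially.

*Proof.* Put $N_0=0$ and $N_{i+1}=\alpha^{-1}(N_i)\subset F\subset G$. This is an ascending chain with $\alpha(N_{i+1})=N_i$. If $N_{i+1}=N_i$ and $i\ge1$, then applying $\alpha$ gives $N_i=N_{i-1}$. The chain stabilises, so $N_1=0$. Hence $F\cong G$.

Suppose that $0\ne N\subset G$ and $N\cap F=0$. Let $\mathfrak p$ be a minimal prime of the support of $N$. Then
$$N_{\mathfrak p}\oplus H^0_{\mathfrak p}(F_{\mathfrak p})\subset H^0_{\mathfrak p}(G_{\mathfrak p}).$$
The two local cohomology modules have the same finite length, because $F\cong G$. This contradicts $N_{\mathfrak p}\neq0$. ∎

*Proof of Theorem A.* The statement is local, so we may work in the setting of Section 3. Let $F$, $G$, $T$ be the modules of sections of $\mathcal F$, $\mathcal G$, $\mathcal T$.

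By Proposition 4.2(1) and Lemma 4.1 with $j=k=1$, there is a linear map
$$\beta\colon F\to\operatorname{Ext}^{c+1}_S(S/I^2,\omega_S)\cong T$$
such that $\sigma\beta$ is injective. In particular, $\beta$ is injective and $\beta(F)\cap\ker\sigma=0$.

The module $F$ is supported in codimension at least 4 by Proposition 4.2(2). All associated primes of $T/G$ have height 3 by Lemma 2.1. Hence $\beta(F)\subset G$.

By hypothesis, $\alpha\colon F\to G$ is surjective. Lemma 5.1, applied to $\beta(F)\subset G$, now gives $G\cap\ker\sigma=0$. So $\ker\sigma$ embeds in $T/G$.

By Proposition 3.2, $R\cdot\mathrm{ob}\subset\ker\sigma$. Every associated prime of $R\cdot\mathrm{ob}$ therefore has height 3. The support of this module is the obstruction locus. ∎

## 6. Proofs of Theorem B and Corollary C

For the Calabi–Yau case we need a lifting lemma. It combines the argument of Du Bois and Jarraud [DJ] with derived de Rham cohomology, which Pridham [Pr] used for semiregularity.

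**Lemma 6.1.** If $X$ is proper and Du Bois, then $H^q(X,L_{X_A/A'})\to H^q(X,\underline\Omega^1_X)$ is surjective for every $q$.

*Proof.* Let $D$ be the derived de Rham complex of $X_A/A'$ modulo the step $F^2$ of its Hodge filtration. Let $\underline D=\underline\Omega^\bullet_X/F^2$. Pulling back to a proper hypercovering of $X$ by smooth varieties gives a morphism of triangles
$$\begin{array}{ccccc}L_{X_A/A'}[-1]&\to&D&\to&\mathcal O_{X_A}\\ \downarrow&&\downarrow&&\downarrow\\ \underline\Omega^1_X[-1]&\to&\underline D&\to&\mathcal O_X.\end{array}$$
It is $A'$-linear, where $A'$ acts on the bottom row through its residue field.

The Hodge spectral sequence of $\underline\Omega_X^\bullet$ degenerates at $E_1$. So $H^i(X^{\rm an},\mathbb C)$ surjects onto $H^i(\underline D)$ and onto $H^i(\mathcal O_X)$. For the same reason, $H^q(\underline\Omega^1_X)\to H^{q+1}(\underline D)$ is injective.

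By Bhatt's theorem [Bh], the Hodge-completed derived de Rham cohomology of any finite type $\mathbb C$-scheme is naturally its singular cohomology. Apply this to $X_A$ over $\mathbb C$. Its Hodge-completed derived de Rham complex maps to $D$, so both surjections above factor through $H^i(D)$.

In particular, $H^i(\mathcal O_{X_A})\to H^i(\mathcal O_X)$ is surjective. By cohomology and base change, its kernel is $\mathfrak m_AH^i(\mathcal O_{X_A})$. Nakayama's lemma then shows that $\rho\colon H^i(D)\to H^i(\mathcal O_{X_A})$ is surjective.

Take $v\in H^q(\underline\Omega^1_X)\subset H^{q+1}(\underline D)$, and lift it to $w\in H^{q+1}(D)$. The class $\rho(w)$ maps to zero in $H^{q+1}(\mathcal O_X)$. Hence $\rho(w)=\rho(w')$ for some $w'\in\mathfrak m_{A'}H^{q+1}(D)$. The class $w-w'$ still maps to $v$. It lies in $\ker\rho$, so it comes from $H^q(L_{X_A/A'})$. ∎

*Proof of Theorem B.* Assume that $\mathrm{ob}\in\operatorname{Ext}^2(\Omega^1_X,\mathcal O_X)$ vanishes locally.

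Let $C$ be the cone of $\Omega^1_X\to\underline\Omega^1_X$. Outside a finite set, $C$ agrees with $C_0$. By (2.2), the sheaves $\mathcal Ext^i(C,\mathcal O_X)$ have finite support for $i\le2$. The local-to-global spectral sequence therefore shows that
$$\operatorname{Ext}^3(C,\mathcal O_X)\to H^0(X,\mathcal Ext^3(C,\mathcal O_X))$$
is injective. So $\mathrm{ob}$ maps to zero in $\operatorname{Ext}^3(C,\mathcal O_X)$, and it is the image of a class
$$s\in\operatorname{Ext}^2(\underline\Omega^1_X,\mathcal O_X).$$
We show that $s=0$.

*Fano case.* Put $\mathcal L=\omega_X^{-1}$, so that $s\in H^2(X,K\otimes\mathcal L)$. Since $X$ is Du Bois, and pre-1-Du Bois outside a finite set, the maps $H^i_x(\Omega^1_{X,h})\to H^i_x(\underline\Omega^1_X)$ are surjective by [KW, Theorem 3.5]. Thus $\alpha$ is injective. By Lemma 2.1, so is $\mathcal F\to\mathcal T$.

Since $\mathrm{ob}$ vanishes locally, $s$ has zero image in $H^0(X,\mathcal F\otimes\mathcal L)$. Proposition 4.2(3) gives $s=0$.

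*Calabi–Yau case.* By Serre duality, it suffices to show that $s$ induces the zero map $H^{n-2}(\underline\Omega^1_X)\to H^n(\mathcal O_X)$. By (2.1), this map kills the image of $H^{n-2}(L_{X_A/A'})$. By Lemma 6.1, that image is everything. ∎

*Proof of Corollary C.* A normal pre-1-Du Bois variety is Du Bois. Suppose that a deformation lifts near every point of codimension 3. By Theorem A its obstruction locus is empty. If $X$ is affine, this means $\mathrm{ob}=0$. In the other two cases, $\mathrm{ob}=0$ by Theorem B.

In case (1), $X$ is smooth in codimension 3.

In case (2), $X$ is smooth in codimension 2. A general three-dimensional linear section of an affine chart is Gorenstein and terminal, so it has hypersurface singularities [KM, §5.3]. Thus $X$ is lci along this section, and the non-lci locus of $X$ has codimension at least 4. Affine lci varieties are unobstructed, so the condition in codimension 3 holds. ∎

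**Remark.** These results contain the Calabi–Yau theorems of [FL1] and [Ni] for proper varieties. A canonical Gorenstein variety is lci in codimension 2. If it is strict 1-Du Bois, it is therefore smooth in codimension 2 by [MP]. Moreover $\mathcal T=\mathcal F$ in that case, and this sheaf vanishes in codimension 3 by Proposition 4.2(2). Theorem B also contains the algebraic case of Friedman's theorem on isolated lci Du Bois singularities [Fr], without the assumption $H^1(\mathcal O_X)=0$.

## 7. Toric varieties

Let $\Gamma$ be a lattice polygon whose edge vectors $d_1,\dots,d_m$, taken in cyclic order, are primitive. Put
$$V=\Big\{t\in\mathbb C^m:\sum t_id_i=0\Big\},\qquad \mathbf 1=(1,\dots,1)\in V.$$
Altmann [Al] proves that the subscheme of $V$ defined by $\sum t_i^kd_i=0$ for all $k\ge2$ is invariant under translation by $\mathbb C\mathbf 1$. Its quotient, at the origin of $V/\mathbb C\mathbf 1=T^1_{X_\Gamma}$, is the miniversal base of $X_\Gamma$.

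**Lemma 7.1.** If $\Gamma$ is a triangle or a parallelogram, then $X_\Gamma$ is unobstructed. Otherwise some first-order deformation of $X_\Gamma$ does not extend to $\mathbb C[\epsilon]/\epsilon^3$.

*Proof.* For a triangle, $V=\mathbb C\mathbf 1$. For a parallelogram, $V=\{t_1=t_3,\ t_2=t_4\}$. In both cases all the equations vanish on $V$.

Conversely, suppose that every first-order deformation extends to second order. The equations are homogeneous, so $\sum t_i^2d_i$ vanishes on $V$. By polarisation, $V$ is closed under coordinatewise multiplication.

Thus $V$ is a unital subalgebra of $\mathbb C^m$ of dimension $m-2$. It is spanned by the indicator functions of the blocks of a partition of $\{1,\dots,m\}$ into $m-2$ blocks. The $d_i$ sum to zero over each block, so each block has at least two elements. Hence $m\le4$. If $m=4$, the edges form two opposite pairs. ∎

**Lemma 7.2.** Let $Z$ be an affine variety with isolated singularities, and let $\mathbb T$ be a torus.

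1. If $Z$ is unobstructed, so is $Z\times\mathbb T$.
2. Let $\xi\in T^1_Z$ and $h\in\mathcal O(\mathbb T)$. If the class $\xi\otimes h\in T^1_{Z\times\mathbb T}=T^1_Z\otimes\mathcal O(\mathbb T)$ extends to second order, then so does $h(1)\xi$.

*Proof.* (1) Let $\mathcal Z$ be the miniversal formal deformation of $Z$, over $\mathbb C[[u_1,\dots,u_e]]$. Let $\xi_1,\dots,\xi_e$ be the corresponding basis of $T^1_Z$. For $g\in(\mathcal O(\mathbb T)\otimes\mathfrak m_A)^e$, the substitution $u_i\mapsto g_i$ gives a deformation $g^*\mathcal Z$ of $Z\times\mathbb T$ over $A$. Such a deformation lifts to $A'$, because $g$ does.

We show by induction on length that every deformation has this form. Let $\mathcal Y$ be a deformation over $A'$ that restricts to $g^*\mathcal Z$, and choose a lift $g'$ of $g$. The liftings $\mathcal Y$ and $g'^*\mathcal Z$ differ by a class $\sum\xi_i\otimes h_i$ with $h_i\in\mathcal O(\mathbb T)\otimes J$. Replacing each $g_i'$ by $g_i'+h_i$ gives $\mathcal Y$.

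(2) Let $\mathcal Y$ be an extension over $A=\mathbb C[\epsilon]/\epsilon^3$. Since $\mathbb T$ is smooth, the projection to $\mathbb T$ lifts to a morphism $\mathcal Y\to\mathbb T\times\operatorname{Spec}A$. It is flat by the fibrewise criterion. Its fibre over $1\in\mathbb T$ is a deformation of $Z$ over $A$. The forgetful map $T^1_{Z\times\mathbb T/\mathbb T}\to T^1_{Z\times\mathbb T}$ is an isomorphism, so this fibre has first-order class $h(1)\xi$. ∎

*Proof of Theorem D.* Each two-dimensional face $\Gamma$ of $P$ gives an open subset
$$X_\Gamma\times\mathbb T=\{\chi\ne0\}\subset X_P,$$
where $\chi$ is a character of the torus $\mathbb T$ that is regular on $X_P$. These open sets contain all points of codimension at most 3.

Suppose that every $\Gamma$ is a triangle or a parallelogram. Then these open sets are unobstructed by Lemmas 7.1 and 7.2(1). Since $X_P$ is pre-1-Du Bois, it is unobstructed by Corollary C.

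Suppose instead that some $\Gamma$ is neither. Choose $\xi\in T^1_{X_\Gamma}$ that does not extend to second order. Formation of $T^1$ commutes with localisation, so for large $k$ the class $\xi\otimes\chi^k$ is the restriction of some $\eta\in T^1_{X_P}$. By Lemma 7.2(2), $\eta$ does not extend to second order.

The statement on terminal varieties is Corollary C(2). In dimension at most two, terminal varieties are smooth. ∎

A deformation $X_A$ of a normal $\mathbb Q$-Gorenstein variety is *$\mathbb Q$-Gorenstein* if every $\omega^{[m]}_{X_A/A}$ is flat over $A$ and restricts to $\omega_X^{[m]}$. Here $\omega^{[m]}_{X_A/A}$ is the pushforward of the $m$-th power of the relative canonical bundle of the smooth locus.

*Proof of Corollary E.* Let $X$ be a terminal toric Fano variety. We may assume $\dim X\ge3$, since otherwise $X$ is a smooth Fano variety. Let $P$ be the convex hull of the primitive ray generators of its fan. Then
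$$R=\bigoplus_{m\ge0}H^0(X,\omega_X^{[-m]})$$
is the coordinate ring of $X_P$. By terminality, the proper faces of $P$ contain no lattice points except their vertices. So the edges have length one, and the two-dimensional faces are unimodular triangles or unit parallelograms. By Theorem D, $\operatorname{Spec}R$ is unobstructed.

Let $X_A$ be a $\mathbb Q$-Gorenstein deformation. We have $H^1(X,\omega_X^{[-m]})=0$ for $m\ge0$. Hence
$$R_A=\bigoplus_{m\ge0}H^0(X_A,\omega_{X_A/A}^{[-m]})$$
is a flat graded deformation of $R$. The obstruction to a graded lifting is the usual obstruction class, viewed in the degree-zero summand of $T^2_R$. It vanishes, so there is a flat graded lifting $R_{A'}$.

The scheme $X'=\operatorname{Proj}R_{A'}$ is a flat lifting of $X_A$. The sheaves $\mathcal O_{X'}(m)$ are flat over $A'$ and restrict to $\omega^{[-m]}_{X_A/A}$.

Let $U\subset X$ be the smooth locus. On $U$, the sheaves $\mathcal O_{X'}(m)$ are the powers of the line bundle $\mathcal O_{X'}(1)$. Both $\mathcal O_{X'}(-1)|_U$ and $\omega_{X'/A'}|_U$ lift $\omega_{X_A/A}|_U$. Since $X$ is Cohen–Macaulay and smooth in codimension 2, we have $H^1(U,\mathcal O_U)=H^1(X,\mathcal O_X)=0$. So these two liftings are isomorphic.

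An $A'$-flat coherent sheaf whose restriction to $X$ is reflexive equals the pushforward of its restriction to $U$. Therefore $\omega^{[m]}_{X'/A'}\cong\mathcal O_{X'}(-m)$ for all $m$, and $X'$ is a $\mathbb Q$-Gorenstein lifting. ∎
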